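\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Arm}{\mathrm{Arm}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\sgn}{\mathrm{sgn}}
\title{Planar random-cluster model: sharp crossing estimates in the critical phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to multiplicative constants, the probability that the critical random-cluster model on $\Z^2$ with free boundary conditions crosses a quad, for every $q\in[1,4]$. If the extremal distance is of order one and the conformal centre of the quad is at distance $R$ from its boundary, this probability is of order $(\sqrt{4-q}+1/\log R)^2$. The constants depend neither on $q$ nor on the roughness of the boundary. This extends the crossing theorem of Duminil-Copin, Manolescu and Tassion to $q=4$ and gives its optimal dependence on $q$.

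We also compute the half-plane one-arm probability up to constants for all $q\in[1,4]$. For $q=4$ it is of order $(\log R)/R$, which disproves the conjectured order $1/R$.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

Much of the theory of critical planar percolation rests on bounds for crossing probabilities, known as Russo--Seymour--Welsh (RSW) estimates. In a dependent model they are most useful when they are insensitive to the boundary, because the domain left after an exploration is fractal and carries whatever boundary conditions the exploration produced. Duminil-Copin, Manolescu and Tassion \cite{DMT} proved such bounds for the random-cluster model with $1\le q<4$.

Their theorem leaves out $q=4$, the last value for which the phase transition is continuous, and it does not say how the bounds degenerate as $q$ approaches $4$. At $q=4$ the limiting loops avoid the boundary, so the order of the probability of touching it cannot be read from the scaling limit. In this paper we find this order, uniformly over all $q\in[1,4]$ and all boundaries.

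\subsection{Definition of the random-cluster model}

Let $G$ be a finite graph and let $\xi$ be a partition of some of its vertices. The random-cluster measure $\phi^\xi_G$ gives a set $\omega$ of open edges a probability proportional to $(\frac p{1-p})^{|\omega|}q^{k(\omega^\xi)}$. Here $k(\omega^\xi)$ counts clusters after each class of $\xi$ has been wired into one vertex. Free and wired boundary conditions are denoted $0$ and $1$. We take $q\in[1,4]$ and the critical value $p=\sqrt q/(1+\sqrt q)$ \cite{BD}.

Write $\sqrt q=2\cos\gamma$ and $\gamma=\pi\ep/2$, so that $\ep\in[0,\frac23]$ is of order $\sqrt{4-q}$. For $R\ge1$ set
\[
\theta(R):=\ep+\frac1{\log 2R},\qquad L(R):=\frac{R^\ep}{\theta(R)} .
\]
The following are immediate, for $1\le r\le R$:
\begin{equation}\label{eq:L}
L(2R)\le CL(R),\quad L(R)\ge c\log 2R,\quad \frac{L(R)}{L(r)}\ge\Big(\frac Rr\Big)^{\ep},\quad \sum_{1\le 2^k\le R}L(2^k)\le C\frac{L(R)}{\theta(R)}.
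\end{equation}

\subsection{Crossing probabilities in quads}

A \emph{domain} $\D$ consists of a simple loop $\partial\D$ of $\Z^2$ and the edges it encloses. A \emph{quad} is a domain with four vertices $a,b,c,d$ in counterclockwise order on $\partial\D$. Its interior is conformally equivalent to a rectangle $(0,1)\times(0,\ell)$, with the arcs $(ab)$ and $(cd)$ sent to the horizontal sides. The number $\ell=\ell_\D$ is the \emph{extremal distance}. Let $z_\D$ be the point sent to the centre of the rectangle, and let $R_\D:=1+\mathrm{dist}(z_\D,\partial\D)$.

\begin{theorem}[Sharp crossing estimates in general quads]\label{thm:main}
For every $M\ge1$ there exist $c,C>0$, depending on $M$ only, such that for all $q\in[1,4]$, all quads $(\D,a,b,c,d)$ and all boundary conditions $\xi$ on $\partial\D$:
\begin{enumerate}
\item[(i)] if $\ell_\D\le M$, then $\phi^\xi_\D[(ab)\lr(cd)]\ge c\,\theta(R_\D)^2$;
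\item[(ii)] if $\ell_\D\ge M^{-1}$, then $\phi^\xi_\D[(ab)\lr(cd)]\le 1-c\,\theta(R_\D)^2$;
\item[(iii)] if $M^{-1}\le\ell_\D\le M$, then $\phi^0_\D[(ab)\lr(cd)]\le C\,\theta(R_\D)^2$.
\end{enumerate}
\end{theorem}

For $q<4$, items (i) and (ii) give the main theorem of \cite{DMT} with the constant $c(M)(4-q)$, and (iii) shows that the factor $4-q$ is optimal. For $q=4$, the free crossing probability of \emph{every} quad with $M^{-1}\le\ell_\D\le M$ is of order $(\log 2R_\D)^{-2}$. We do not try to optimise the dependence on $M$.

Crossing estimates in general quads were first obtained for $q=2$ in \cite{CDH}, then for $1\le q<4$ in \cite{DMT}. For $q=4$, the estimates of \cite{DST} apply only when the crossing need not touch a free boundary. More recently, the bulk exponents for $q=4$ were computed in \cite{Chen}, and convergence to $\mathrm{CLE}(4)$ was proved in \cite{ADHLM}. Convergence of interfaces to SLE for each fixed $q\in[1,4]$ is announced in \cite{OAIa}. These statements give neither a rate at $q=4$ nor uniformity in $q$, and we do not use them.

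\subsection{The one-arm probability in the half-plane}

Let $\La_r(x)$ be the box of radius $r$ around $x$, and let $\La_r=\La_r(0)$ and $\mathbb H=\Z\times\Z_+$. Set $\pi_1^+(R):=\phi^0_{\mathbb H}[0\lr\partial\La_R]$.

\begin{theorem}\label{thm:arm}
Uniformly in $q\in[1,4]$ and $R\ge8$,
\[
\pi_1^+(R)\asymp\phi^0_{\La_R\cap\mathbb H}\big[0\lr\La_{R/8}((0,R/2))\big]\asymp \frac{L(R)}R .
\]
In particular, $\pi_1^+(R)$ is of order $R^{\ep-1}$ for fixed $q<4$, and of order $(\log R)/R$ for $q=4$.
\end{theorem}

Question 1 of \cite{DMT} asks for a proof that, when $q=4$, one has $\pi_1^+(R)\asymp1/R$ and free crossing probabilities of rectangles tend to $0$. Theorem~\ref{thm:arm} shows that the first assertion is false. Theorem~\ref{thm:main} proves the second with the exact rate; without a rate, it can also be deduced from \cite{ADHLM}.

To our knowledge, $\pi_1^+$ was known up to constants only for $q=1$ \cite{IP,Zhou} and $q=2$ \cite{DHN}. A pure power law for a different quantity, the length of the interface at fixed $q<4$, is announced in \cite{OAIb}. Logarithmic corrections have long been predicted by physicists for the four-state Potts model \cite{CNS} and for the related open Heisenberg chain \cite{AQ}.

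\subsection{Idea of the proof of the main theorem}

Call a finite subgraph $G$ of $\Z^2$ \emph{hole-free} if it contains every edge enclosed by one of its cycles. Equivalently, the duals of the edges missing from $G$ form a connected graph. A \emph{stub} is a missing half-edge at a vertex of $G$. We write $\St(G)$ for the set of stubs, and a connection to a stub means a connection to its vertex.

We borrow the following set-up from \cite{DMT}. A hole-free graph is \emph{$R$-centred} if it contains $\La_{2R}$ but not $\La_{3R}$. An \emph{$r$-seed} of $G$ is a box $\La_r(x)$, with $x\in r\Z^2$, such that $G-x$ is $r$-centred. Let
\[
p(R):=\inf\big\{\phi^0_G[\La_R\lr\St(G)\text{ in }\La_{9R}]:\ G\text{ is $R$-centred}\big\}.
\]

\begin{proposition}\label{prop:touch}
For all $R\ge1$, $p(R)\ge c\,\theta(R)$.
\end{proposition}

As in \cite{DMT}, we combine a first moment estimate with a renormalization. The lower bound is a version of \cite[Proposition~1.8]{DMT} that does not degenerate at $q=4$.

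\begin{proposition}[first moment, lower bound]\label{prop:lower}
There is a constant $A$ such that, for $R\ge Ar$ and every $R$-centred $G$,
\[
\sum_{S\ r\text{-seed}}\phi^0_G[S\lr\La_R\text{ in }\La_{8R}]\ge c\,\frac{L(R)}{L(r)}.
\]
\end{proposition}

The main new geometric input is an upper bound of the same order, valid for every boundary. Let $\Arm(x;r,R):=\{\La_r(x)\lr\partial\La_R(x)\}$, understood as the sure event if $r\ge R$. Set
\[
U(r,R):=\sup\sum_{x\in X}\phi^0_G[\Arm(x;r,R)].
\]
The supremum is over hole-free $G$ and sets $X$ contained in a box of radius $R$, whose points are at mutual distance at least $r$ and satisfy $\La_r(x)\not\subset G$.

\begin{proposition}[first moment, upper bound]\label{prop:upper}
For $1\le r\le R$, $\ U(r,R)\le C(R/r)^{C\ep}L(R)/L(r)$.
\end{proposition}

If some occurrences of $r$ or $R$ in the definition of $U$ are multiplied by fixed constants, only the prefactor changes, as one sees by splitting $X$ into boundedly many subsets. We use this without further mention. The upper bound makes a second moment computation possible on a rough boundary, with the following outcome.

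\begin{proposition}[renormalization]\label{prop:ren}
For $R\ge Ar$,
\[
p(R)\ge c\min\Big\{\frac{L(R)}{L(r)}\,p(r),\ \Big(\frac rR\Big)^{C\ep}\theta(R)\Big\}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:touch}]
Fix a large constant $K$, and let $r$ be the largest integer with $L(r)\le L(R)/K$. If there is none, then $R$ is bounded by \eqref{eq:L}, and finite energy suffices. Otherwise \eqref{eq:L} gives $R\ge Ar$ and $(R/r)^\ep\le L(R)/L(r)\le CK$. Hence $p(R)\ge\min\{p(r),c'\theta(R)\}$. Since $\theta$ is decreasing, the claim follows by induction.
\end{proof}

Both first moment bounds rely on Theorem~\ref{thm:arm}, which we deduce from an exact formula in a half-strip (Proposition~\ref{prop:exact}).

\subsection{Origin of the logarithm when $q=4$}

The following identity is not needed later, but it explains the logarithm. For $q=4$ and any domain $\D$ containing $0$, the loop representation satisfies
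\begin{equation}\label{eq:four}
\sum_{s\in\St(\D)}\phi^0_\D[\text{the loop crossing $s$ surrounds }0]=4\,\phi^0_\D[\text{number of loops surrounding }0].
\end{equation}
To see this, orient the loops with primal clusters on their left. Weight each left turn by the index of its loop around $0$, and each right turn by minus this index. The expected total weight is the right-hand side. Flipping an edge exchanges two loops of indices $i,j$, each turning there once, with one loop of index $i+j$ turning there twice in the opposite direction. The first configuration is $\sqrt q=2$ times as likely as the second. Thus edges contribute nothing on average, and only stubs remain.

For $\D=\La_R$, the right-hand side of \eqref{eq:four} is at least $c\log R$ by RSW, and the left-hand side is at most $CR\,\pi_1^+(R)$. This already rules out $\pi_1^+(R)\asymp 1/R$.

\subsection{Organisation of the paper}

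Section~\ref{sec:back} lists standard tools. Section~\ref{sec:ren} proves Proposition~\ref{prop:ren}, Section~\ref{sec:quads} proves Theorem~\ref{thm:main}, and Section~\ref{sec:first} proves Propositions~\ref{prop:lower} and~\ref{prop:upper}. Theorem~\ref{thm:arm} is proved in Section~\ref{sec:arm}, which uses only Section~\ref{sec:back} and Lemma~\ref{lem:flux} from the rest of the paper.

\paragraph{Convention regarding constants.} The constants $c,C$ and those implicit in $\asymp$ and $O(\cdot)$ may change from line to line, and never depend on $q$. Integer parts are omitted.

\section{Background}\label{sec:back}

We use freely the FKG inequality, the spatial Markov property, finite energy, duality, and monotonicity in the boundary conditions \cite{Gri}. Missing edges count as closed, so $\phi^0_G$ is increasing in $G$.

For $B=\La_r(x)$ let $\overline B=\La_{2r}(x)$. By \cite{DST},
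\begin{equation}\label{eq:RSW}
\phi^0_{\overline B}[\text{an open circuit surrounds }B]\ge c_{\rm cir}>0.
\end{equation}
This is stated there for fixed $q\in[1,4]$, but the proof is uniform in $q$. It establishes $u_{7n}\le Cu_n^2$, where $u_n$ is the free probability of a circuit at scale $n$. The constant $C$ is bounded for $q\in[1,4]$, as it is built from self-duality bounds such as $1/(1+q^2)$. Since $\inf_nu_n>0$ for each $q$, iteration forces $u_n\ge1/C$ for all $n$. Our constants depend on the model only through $c_{\rm cir}$.

We record the usual consequences of \eqref{eq:RSW} and of its dual.

\medskip\noindent(P1) \emph{Chains.} Suppose two boxes are joined by boundedly many overlapping boxes of comparable size, whose doubles lie in the graph. With probability at least $c$, they are surrounded by open circuits that are connected to each other. By FKG, arms reaching these boxes can be glued at constant cost. An open chain may end on a straight wired side, and a dual chain on a straight free side.

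\medskip\noindent(P2) \emph{Annuli.} Any subgraph of $\overline B\setminus B$, with any wiring on the boundary of this annulus, fails to be crossed with probability at least $c$. Hence $\Arm(x;r,R)$ has probability at most $C(r/R)^c$, given the edges outside $\La_R(x)\setminus\La_r(x)$. Discovering clusters one at a time also shows that the number of clusters of $\overline B\setminus B$ that cross it is dominated by a geometric variable, given the edges outside the annulus.

\medskip\noindent(P3) \emph{Mixing.} If $G\subset\overline B$, if $\xi$ wires only vertices of $\partial\overline B$, and if $E$ is an increasing event depending on $B$, then $\phi^\xi_G[E]\le C\phi^0_G[E]$. If instead $\overline B\subset G$, then conditioning edges of $B$ to be open multiplies by at most $C$ the probability of an increasing event depending on the outside of $\overline B$. These follow by conditioning on the outermost dual circuit and on the innermost open circuit, respectively.

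\section{The renormalization step: proof of Proposition~\ref{prop:ren}}\label{sec:ren}

Let $G$ be $R$-centred. By Proposition~\ref{prop:lower}, there is a family $\mathcal S$ of $r$-seeds meeting $\La_{8R}$, with centres at mutual distance at least $100r$, such that
\[
\sum_{S\in\mathcal S}\phi^0_G[S\lr\La_R\text{ in }\La_{8R}]\ge cL(R)/L(r).
\]
For $S=\La_r(x)$, let $F_S$ be the event that $S$ is surrounded by an open circuit in $\overline S$ and is connected to $\St(G)$ in $\La_{9r}(x)$. Then $\phi^0_G[F_S]\ge c_{\rm cir}p(r)$.

Fix $t\le c_{\rm cir}p(r)$ and mark each seed independently with probability $t/\phi^0_G[F_S]$. Let $E_S$ be the event that $S$ is marked, $F_S$ occurs, and $S\lr\La_R$ in $\La_{8R}$. Each $E_S$ implies $\La_R\lr\St(G)$ in $\La_{9R}$. With $u:=tL(R)/L(r)$, the FKG inequality gives $\sum_S\mathbb P[E_S]\ge cu$.

We now bound the sum over pairs. For dyadic $s\in[50r,20R]$, let $Y$ be a maximal $s$-separated set of centres. Suppose $S,S'$ have centres $x,x'$ at distance in $[s,2s)$, and pick $y\in Y$ within distance $s$ of $x$. By (P3),
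\[
\mathbb P[E_S\cap E_{S'}]\le Ct^2\,\phi^0_G[\Arm(x;18r,\tfrac s5)]\,\phi^0_G[\Arm(x';18r,\tfrac s5)]\,\phi^0_G[\Arm(y;4s,\tfrac R2)].
\]
Sum over $x,x'\in\La_{3s}(y)$ and then over $y$, using Proposition~\ref{prop:upper} each time. Summing finally over $s$ with \eqref{eq:L}, we get
\[
\sum_{S\ne S'}\mathbb P[E_S\cap E_{S'}]\le Ct^2\Big(\frac Rr\Big)^{C\ep}\sum_s\frac{L(s)^2}{L(r)^2}\frac{L(R)}{L(s)}\le C\Big(\frac Rr\Big)^{C\ep}\frac{u^2}{\theta(R)}.
\]
By inclusion--exclusion, $\mathbb P[\bigcup_SE_S]\ge cu/2$ whenever $u\le c'(r/R)^{C\ep}\theta(R)$. Taking the largest admissible $t$ concludes the proof.\qed

\section{Crossings in general quads: proof of Theorem~\ref{thm:main}}\label{sec:quads}

\subsection{Boxes facing an arc}

Let $\Omega$ be the interior of $\partial\D$, and let $d(\cdot)$ be the distance to $\partial\Omega$. Let $\Psi$ map the unit disc conformally onto $\Omega$, with $\Psi(0)=z$. We use two classical estimates \cite{Law,Pom}.
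\begin{itemize}
\item \emph{Koebe.} One has $d(\Psi(w))\asymp(1-|w|)|\Psi'(w)|\ge c(1-|w|)^2d(z)$. Points at bounded hyperbolic distance have comparable values of $d$, and are joined by a chain as in (P1) when these values are large.
\item \emph{Beurling.} Brownian motion from $z$ reaches distance $Kd(z)$ inside $\Omega$ with probability at most $CK^{-1/2}$. A connected subset of $\overline\Omega$ of diameter at most $\eta\, d(z)$ has a preimage of diameter at most $C\sqrt\eta$.
\end{itemize}

\begin{lemma}\label{lem:face}
Let $I$ be a boundary arc of harmonic measure at least $\delta$ seen from $z$. There is a point $z'$, within hyperbolic distance $C(\delta)$ of $z$, such that every connected subset of $\overline\Omega$ containing $z'$ and of diameter at most $100\,d(z')$ meets $\partial\Omega$ only in $I$.
\end{lemma}

\begin{proof}
Assume that $\Psi^{-1}(I)$ is centred at $1$, and let $V=\{\frac12\le|w|<1,\ |\arg w|\le\delta\}$. By Beurling's estimate, a connected set joining $\Psi(V)$ to $\partial\Omega\setminus I$ has diameter at least $c\delta^2d(z)$. It therefore suffices to find $w\in V$ with $d(\Psi(w))<c\delta^2d(z)/100$ and $1-|w|\ge c(\delta)$. A univalent map $f$ has finite radial limits almost everywhere, so $\inf_V(1-|w|)|f'(w)|=0$. Compactness of the class of normalised univalent maps makes the choice of $w$ uniform.
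\end{proof}

Suppose $d(z)$ is large in terms of $\delta$. Let $x$ be a vertex closest to $z'$, and choose $\rho$ so that $\D-x$ is $\rho$-centred. We call $\La_\rho(x)$ a \emph{box facing $I$}. Its radius is comparable to $d(z)$. All stubs of $\D$ in the component of $x$ in $\D\cap\La_{10\rho}(x)$ belong to vertices of $I$.

In the rest of this section $z=z_\D$ and $R=R_\D$, and multiplicative constants may depend on $M$.

\subsection{Proof of items (i) and (ii)}

For (i) we may take $\xi=0$. Both $(ab)$ and $(cd)$ have harmonic measure at least $\delta(M)$ from $z$. If $R$ is large, take a box facing each of them. By Proposition~\ref{prop:touch}, each box is connected to its arc with probability at least $c\,\theta(R)$, and (P1) glues the two connections. If $R$ is bounded, Beurling's estimate provides a curve of bounded diameter from $(ab)$ to $(cd)$. The faces it meets contain a lattice crossing, and finite energy concludes.

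For (ii) we may take $\xi=1$. The edges of $\partial\D$ are then independent of everything else. The duals of the other edges follow the free measure on the graph of faces of $\D$, which is hole-free. The same argument gives, with probability at least $c\,\theta(R)^2$, a dual path between a face bordering $(bc)$ and a face bordering $(da)$. Closing the two corresponding edges of $\partial\D$ prevents a crossing.\qed

\subsection{Proof of item (iii)}

We may assume that $\theta(R)$ is small in terms of $M$. All four arcs have harmonic measure at least $\delta=\delta(M)$. Let $J\supset(ab)$ be the arc obtained by extending $\Psi^{-1}(ab)$ by an angle $\delta$ at each end, and define $J'\supset(cd)$ likewise.

Brownian motion in the disc has probability at least $c$ to stay within $\delta/10$ of the radius ending at the middle of $\Psi^{-1}(bc)$. By Beurling's estimate, some such trajectory has its image in $\La_{CR}(z)$. The same holds for $(da)$. Following the faces met by these two curves, we get a lattice crosscut $\Gamma\subset\La_{CR}(z)$ from a vertex $g\in(da)$ to a vertex $g'\in(bc)$, whose preimage stays at distance at least $c$ from $\Psi^{-1}(J\cup J')$.

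Let $P=\phi^0_\D[\,\cdot\mid\Gamma\text{ open}]$. The two sides of $\Gamma$ are independent under $P$, so
\[
\phi^0_\D[(ab)\lr(cd)]\le P[\Gamma\lr(ab)]\,P[\Gamma\lr(cd)].
\]
By symmetry it suffices to prove $P[\Gamma\lr(ab)]\le C\theta(R)$.

Put $r=Re^{-1/(2\theta(R))}$. Then $r\ge\sqrt{R/2}$, $(R/r)^\ep\le C$ and $L(R)\le CL(r)$. For an $r$-seed $S=\La_r(x)$, let $S^+$ be the component of $x$ in $\D\cap\La_{3r}(x)$; it carries a stub of $\D$. Let $\mathbf N$ be the number of seeds such that $S^+$ meets $J$ and $S^+\lr\Gamma$. The desired bound follows from
\begin{equation}\label{eq:N}
P[\mathbf N]\le C\qquad\text{and}\qquad P[\mathbf N\mid\Gamma\lr(ab)]\ge c\log(R/r).
\end{equation}

\paragraph{The first bound in \eqref{eq:N}.} If $S^+$ meets $J$, then by Beurling's estimate the component of $x$ in $\D\cap\La_{2\eta R}(x)$ avoids $\Gamma$, for a small $\eta=\eta(M)$. By (P3), $P[S^+\lr\Gamma]\le C\phi^0_\D[\Arm(x;3r,\eta R)]$. By Proposition~\ref{prop:upper}, the seeds within distance $C'R$ of $z$ contribute at most a constant.

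If $x$ is at distance between $2^kR$ and $2^{k+1}R$ from $z$, with $2^k\ge C'$, then (P2) and (P3) give
\[
P[S^+\lr\Gamma]\le C2^{-ck}\phi^0_\D[\Arm(x;3r,2^{k-2}R)].
\]
These seeds contribute at most $Ck\,2^{(C\ep-c)k}$, which is summable because $\ep$ is small.

\paragraph{The second bound in \eqref{eq:N}.} Condition on the open path $\lambda$ from $\Gamma$ to $(ab)$ that is closest to $(da)$, and let $v$ be its endpoint. The unexplored edges enclosed by $\lambda$, $\Gamma$ and $(vg')$ have the same law as if all other edges were open. The configuration completed in this way dominates $P_v:=\phi^0_\D[\,\cdot\mid(gv)\text{ open}]$. Moreover, every path from $(vg')$ to $(gv)$ meets $\lambda\cup\Gamma$. Hence
\begin{equation}\label{eq:cond}
P[\mathbf N\mid\lambda]\ge\sum_{S:\ S^+\cap J\cap(vg')\ne\emptyset}P_v[S\lr(gv)].
\end{equation}

Let $\zeta=\Psi^{-1}(v)$. For $t=4^{-j}\le\delta/2$, the arcs $I_j^\pm=\Psi(\zeta e^{\pm i[t,2t]})$ have harmonic measure at least $c$ from $\Psi((1-t)\zeta)$. Note that $I_j^+\subset J\cap(vg')$ and $I_j^-\subset(gv)$. By Koebe's estimate, for at least $c\log(R/r)$ values of $j$ there are boxes $B_j^\pm$ facing $I_j^\pm$, with radii at least $Ar$.

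Fix such a $j$, and write $B_j^-=\La_\rho(x)$. On the component of $x$ in $\D\cap\La_{10\rho}(x)$, all vertices carrying stubs of $\D$ are wired under $P_v$. So $P_v$ dominates there the free measure of the full box $\La_{10\rho}(x)$. In the full box, an open circuit around $\La_{4\rho}(x)$ must use an edge missing from $\D$, and such a circuit exists and is connected to $B_j^-$ with probability at least $c$. Thus $P_v[B_j^-\lr(gv)]\ge c$.

Now apply Proposition~\ref{prop:lower} around $B_j^+$, and glue with (P1). It follows that the seeds for which all stubs of $\D$ in $S^+$ lie on $I_j^+$ contribute at least $c$ to \eqref{eq:cond}. The arcs $I_j^+$ are disjoint, so these contributions add up.\qed

\section{First moment estimates: proofs of Propositions~\ref{prop:lower} and~\ref{prop:upper}}\label{sec:first}

\subsection{The parafermionic identity}

A \emph{flat graph} is a finite connected plane graph $H$ with a homomorphism to $\Z^2$ that is injective on the edges at each vertex, preserves their cyclic order, and maps each bounded face bijectively to a unit square. Connected hole-free graphs are flat, but a flat graph may overlap itself. Its stubs all lie in the outer face. A neighbourhood of $H$ and its bounded faces is an immersed disc, so simple closed curves in it turn by $\pm2\pi$.

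A \emph{left side} of $H$ is a vertical path $I$ whose vertices all have a stub pointing left, and whose extremities have stubs prolonging $I$. In this section these stubs are removed from $\St(H)$. For $s\in\St(H)$, let $W(s)$ be the total turning of a simple path that enters $I$ from the left and exits through $s$. It does not depend on the path. Let $\phi^I_H=\phi^0_H[\,\cdot\mid I\text{ open}]$.

The next lemma is the contour identity for Smirnov's observable \cite{Smi}, normalised so that it remains non-trivial at $q=4$; compare \cite{Dum,DST}.

\begin{lemma}\label{lem:flux}
For every flat graph $H$ with left side $I$,
\begin{equation}\label{eq:flux}
\sum_{s\in\St(H)}e^{i\ep W(s)}\phi^I_H[s\lr I]=1+\sum_{e\in I}\phi^I_H[e\text{ lies on no open circuit}].
\end{equation}
Consequently, if $H\subset H'$ are flat with the same left side,
\begin{equation}\label{eq:comp}
\sum_{s\in\St(H')}\cos(\ep W(s))\,\phi^I_{H'}[s\lr I]\le\sum_{s\in\St(H)}\cos(\ep W(s))\,\phi^I_H[s\lr I].
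\end{equation}
\end{lemma}

\begin{proof}
By continuity assume $q<4$. Follow the outer contour of the cluster of $I$ counterclockwise on the medial graph, from a fixed point on the left of $I$. It turns left by $\pi/2$ at closed edges and stubs, and right by $\pi/2$ at open edges. Give each turn the weight $\pm e^{i\ep W}$, with $+$ for left turns. Here $W$ is the angle of the outer normal in the middle of the turn, followed continuously from the initial value $-\pi$. After multiplication by $2i\sin(\ep\pi/4)$ the weights telescope, so their sum depends neither on the configuration nor on $H$.

Fix an edge $e\notin I$. Flipping $e$ pairs the configurations in which the contour visits $e$ once with those in which it visits $e$ twice. The former have one more loop, so they are $\sqrt q$ times as likely. If the single visit has weight $w$, the two visits have weights $-we^{\pm i\gamma}$. Since $\sqrt q=2\cos\gamma$, the expected contribution of $e$ is zero.

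A stub $s$ is visited if and only if $s\lr I$, and then $W=W(s)$. The right side of $e\in I$ is visited if and only if $e$ lies on no open circuit, and then $W=0$. The remaining turns are deterministic. This gives \eqref{eq:flux} up to the constant, which is found by taking $H=I$. The right-hand side of \eqref{eq:flux} decreases with $H$, which gives \eqref{eq:comp}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lower}}

Call a cell $x+[0,r]^2$, with $x\in r\Z^2$, \emph{good} if its $2r$-neighbourhood is contained in $G$. Let $G^-$ be the union of the good cells. Following missing edges of $G$, every bad cell is joined to infinity by bad cells sharing sides, so $G^-$ is hole-free. A common corner of a good and a bad cell is the centre of an $r$-seed.

Let $k=(k_1,k_2)$ be the midpoint of an edge missing from $G^-$ with the smallest Euclidean norm. For $A$ large, $1.9R\le|k|\le4.3R$. By symmetry assume $k_1\ge|k_2|$. Put $h=R/100$ and $H'=[0,6R]\times[k_2-h,k_2+h]$. The left side $I$ of $H'$ lies in the disc of radius $|k|$, at distance at least $R/2$ from its boundary. Let $H$ be the component of $I$ in $H'\cap G^-$.

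There is a dual path $\kappa$ from $k$ to the outside of $H'$ that crosses no edge of $G^-$. It does not exit through $I$. Say that it does not exit through the top side; otherwise exchange top and bottom below.

Let $V=[k_1-\frac h2,k_1+\frac h2]\times[k_2-\frac h2,k_2+h]$, and let $s$ be a stub on the top side of $H'$ with abscissa in $[5R,5.5R]$. By Theorem~\ref{thm:arm} and (P1), $s$ is connected to $I$ in $H'\setminus V$ with $\phi^I_{H'}$-probability at least $cL(R)/R$. Given this, with probability at least $c$, the set $V$ contains a dual circuit around $k$ that is dual-connected to the top side. On these events, every open path from $s$ to $I$ crosses $\kappa$. Therefore
\[
\phi^I_{H'}[s\lr I]-\phi^I_H[s\lr I]\ge\phi^I_{H'}[s\lr I]-\phi^I_{H'}[s\lr I\text{ in }H]\ge cL(R)/R .
\]
For the other stubs of $H'$ this difference is non-negative. All stubs of $H'$ satisfy $\cos(\ep W)\ge\cos(\pi/3)$, so \eqref{eq:comp} yields
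\begin{equation}\label{eq:low}
\sum_{s\in\St(H)\setminus\St(H')}\phi^I_H[s\lr I]\ge cL(R).
\end{equation}

A stub in this sum lies on a side shared by a good and a bad cell. Let $x$ be the nearest corner, at distance $d\le r/2$, and let $S=\La_r(x)$. Inside $\La_{d/2}(s)$ the graph $H$ lies in a half-plane. By Theorem~\ref{thm:arm}, (P2) and (P3),
\[
\phi^I_H[s\lr I]\le C\,\frac{L(d+1)}{d+1}\Big(\frac{d+1}r\Big)^c\phi^I_H[S\lr I].
\]
The sum over the stubs attached to a given $S$ is at most $CL(r)\phi^I_H[S\lr I]$. Hence \eqref{eq:low} gives $\sum_S\phi^I_H[S\lr I]\ge cL(R)/L(r)$.

Finally, apply the second part of (P3) to a box of radius $2h$ containing $I$, and use (P1) inside the disc. This gives $\phi^0_G[S\lr\La_R\text{ in }\La_{8R}]\ge c\,\phi^I_H[S\lr I]$, and the proposition follows.\qed

\subsection{Proof of Proposition~\ref{prop:upper}}

Grouping the points of $X$ around an $s$-separated subset and using (P3) gives $U(r,R)\le CU(r,s)U(4s,R/2)$ for $r\le s\le R/8$. By iteration, it is enough to prove, for some $c_0>0$, that
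\begin{equation}\label{eq:claim}
U(r,R)\le CL(R)/L(r)\qquad\text{whenever }\ep\log(R/r)\le c_0.
\end{equation}
Indeed, the number of iterations is at most $1+\ep\log(R/r)/c_0$. We may assume that $r$ and $R/r$ are large.

The phases in \eqref{eq:flux} cannot be controlled on a rough boundary. We therefore embed $G$ in a flat graph whose boundary is straight at scale $r$.

\paragraph{Step 0: reductions.} Splitting $X$ and dividing $R$ by $4$, we may assume that $X\subset\La_R$, that $X$ is $100r$-separated, and that the arms end on $\partial\La_{2R}$. By (P3) we may assume $G\subset\La_{4R}$.

For each $x\in X$, a dual path crossing only missing edges runs from $\La_r(x)$ to $\partial\La_{5r}(x)$. After a further splitting and a rotation, it contains a simple \emph{arc} $\kappa_x$ that joins two consecutive vertical lines of abscissa in $r\Z+\frac12$ and otherwise lies strictly between them.

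Let $J$ be the upper half of $\partial\La_{2R}$. Every arm crosses $\partial\La_{20r}(x)$. By a union bound and a reflection, it suffices to bound $\sum_x\phi^0_G[B_x\lr J]$, where $B_x$ is a box of radius $r$ centred on $\partial\La_{20r}(x)$.

\paragraph{Step 1: unfolding.} The vertical lines cut $\La_{5R}$ into \emph{columns}. The arcs cut the columns into \emph{rooms}, and their endpoints cut the lines into \emph{doors}. Each door joins two rooms. Let $\T$ be the universal covering tree of the multigraph of rooms and doors, rooted at the leftmost column.

For each $t\in\T$, take a copy of the \emph{entire column} containing the corresponding room. Join neighbouring copies by the horizontal edges that cross the corresponding door. Every finite subtree then gives a flat graph.

Let $\La^\circ\supset G$ be $\La_{5R}$ without the edges crossed by the arcs. Keeping only the room in each copy gives a covering graph of $\La^\circ$ in which unit squares lift to unit squares. Hence every connected hole-free subgraph of $\La^\circ$ lifts isomorphically, and its distinct lifts are disjoint.

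Let $I$ be the left side of the root copy. The graph $\La_{5R}\setminus([-\frac32R,\frac32R]\times[-5R,\frac32R])$ has a lift containing $I$. This lift contains a lift $\tilde J$ of $J$, and it occupies a path $\T_0\subset\T$ with one copy per column.

Let $W(t)$ be the total turning of a simple path that enters $I$ from the left and stops on first entering the copy $t$. It vanishes on $\T_0$ and changes by at most $\pi$ between neighbours. Stubs of the copy $t$ satisfy $|W(s)-W(t)|\le\pi$.

Set $W_0=C_1\log(R/r)$, where $C_1$ is chosen in Step 4. Let $\T_1$ be the set of $t$ within distance $|\La_{5R}|$ of $\T_0$ such that $|W|<W_0$ on the geodesic from the root to $t$. Let $H$ be the flat graph formed by the copies within distance $200$ of $\T_1$. If $c_0$ is small in terms of $C_1$, all stubs of $H$ satisfy $\cos(\ep W(s))\ge\frac12$.

\paragraph{Step 2: the estimate in $H$.} Apply \eqref{eq:comp} to $H$ and to the rectangle $H_-=[-5R,-4R]\times[-5R,5R]$ adjacent to $I$. The common stubs contribute more in $H$ than in $H_-$. The right side of $H_-$ contributes at most $CL(R)$, by Theorem~\ref{thm:arm} and (P3). Hence
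\begin{equation}\label{eq:upH}
\sum_{s\in\St(H)\setminus\St(H_-)}\phi^I_H[s\lr I]\le CL(R).
\end{equation}

Let $\tilde B$ be a lift of some $B_x$ that meets a copy in $\T_1$. From $\tilde B$, follow the lift of $\partial\La_{20r}(x)$ to the room just above $\kappa_x$, then move down a distance $40r$ within that copy. This copy has no door below $\kappa_x$, so its sides are straight free boundaries there. Thus a bounded chain in $H$ leads from $\tilde B$ to a wall of $r$ stubs. The wall determines $x$ and $\tilde B$.

With probability at least $c$, an open circuit surrounds $\tilde J$ within distance $R/4$ of it and is connected to $I$. So by Theorem~\ref{thm:arm} and (P1), each stub $s$ of the wall satisfies $\phi^I_H[s\lr I]\ge c\frac{L(r)}r\phi^I_H[\tilde B\lr\tilde J]$. With \eqref{eq:upH}, this gives
\begin{equation}\label{eq:upB}
\sum_{\tilde B}\phi^I_H[\tilde B\lr\tilde J]\le CL(R)/L(r).
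\end{equation}

\paragraph{Step 3: back to $G$.} Let $\mathrm{Bad}$ be the event that some open path of $G$ starting on $J$, lifted from $\tilde J$, leaves the copies of $\T_1$. Let $G_1,G_2,\dots$ be the lifts of components of $G$ that meet $\tilde J$, and let $G_i'$ be the part of $G_i$ lying in the copies of $\T_1$. A configuration on $G$ induces one on each $G_i$.

Suppose $B_x\lr J$ and $\mathrm{Bad}$ fails. Then for some $i$ and some lift $\tilde B$ of $B_x$, the set $\tilde J$ is connected in $G_i$ to $\tilde B$ but not to $G_i\setminus G_i'$. Conditioning on the clusters of $G_i\setminus G'_i$ shows that this event has probability at most $P_i(\tilde B):=\phi^0_{G'_i}[\tilde B\lr\tilde J]$. The $G'_i$ are disjoint subgraphs of $H$, so
\[
\phi^I_H[\tilde B\lr\tilde J]\ge1-\prod_i(1-P_i(\tilde B))\ge\tfrac12\min\Big\{1,\sum_iP_i(\tilde B)\Big\}.
\]
A union bound and \eqref{eq:upB} now give
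\[
\sum_{x\in X}\phi^0_G[B_x\lr J]\le CL(R)/L(r)+|X|\,\phi^0_G[\mathrm{Bad}].
\]
It remains to show that $\phi^0_G[\mathrm{Bad}]\le(r/R)^2$.

\paragraph{Step 4: large windings are unlikely.} On $\mathrm{Bad}$, a lifted open path reaches a copy $t$ with $|W(t)|\ge W_0$. Consider the first and last doors on the geodesic from $\T_0$ to $t$. There is a simple open path $\lambda$ of $G$, between two midpoints of edges, whose lift joins these two lifted doors and does not otherwise meet them. Its total turning is at least $W_0-\pi$ in absolute value.

The total turning of a simple planar arc is the sum of the increments of the argument seen from its two endpoints. So for one endpoint $y$, the increment of $\arg(\cdot-y)$ along $\lambda$ is at least $W_0/3$ in absolute value.

Let $z$ be the centre of the first face above $y$ that has an edge missing from $G$. The edges crossing $[y,z]$ lift to the same door as $y$, so $\lambda$ avoids $(y,z]$. Hence the increments of $\arg(\cdot-y)$ and $\arg(\cdot-z)$ along any part of $\lambda$ differ by at most $2\pi$.

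Let $\lambda'$ be the part of $\lambda$ from $y$ until it first leaves $\La_{r/2}(y)$. The graph $\La^\circ\cap\La_{r/2}(y)$ is hole-free, because no arc fits in this box. Its components lift isomorphically, so $\lambda'$ does not return to the door of $y$ in the plane. This door contains a vertical segment from $y$ to $\partial\La_{r/2}(y)$. Therefore $\arg(\cdot-z)$ oscillates by at most $4\pi$ on $\lambda'$, and in particular $\lambda'\ne\lambda$.

The curve $[z,y]\cup\lambda'$ thus joins $z$ to the outside of $\La_{r/5}(z)$ with bounded winding, and the rest of $\lambda$ cannot cross it. So every part of $\lambda\setminus\lambda'$ on which $\arg(\cdot-z)$ varies by more than $6\pi$ leaves $\La_{r/5}(z)$. We obtain $cW_0$ vertices of $\lambda$ outside $\La_{r/5}(z)$ at which the values of $\arg(\cdot-z)$ differ pairwise by at least $2\pi$.

Cover $\La_{4R}\setminus\La_{r/5}(z)$ by $C\log(R/r)$ boxes $B$ with $z\notin\overline B$, split into boundedly many families with disjoint doubles. The cover can be chosen among $C(R/r)^2$ deterministic ones. Since $z$ lies in the outer face of $G$, the function $\arg(\cdot-z)$ has a continuous determination on $G$. Hence two of our vertices in the same box $B$ are not connected in $\overline B$, while each is connected to $\partial\overline B$.

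The annuli $\overline B\setminus B$ are therefore crossed by at least $cC_1\log(R/r)$ clusters in total. By (P2), a Chernoff bound for sums of geometric variables, and a union bound over the covers, this has probability at most $(r/R)^2$ when $C_1$ is large. This proves \eqref{eq:claim}.\qed

\section{The one-arm event in the half-plane: proof of Theorem~\ref{thm:arm}}\label{sec:arm}

\subsection{Reduction to a half-strip}

In the strip $\Z\times[0,n]$ and the half-strip $\Z_+\times[0,n]$, wire the top row and leave the rest of the boundary free. Let $b_n$ be the probability that $0$ is connected to the top in the strip. Let $\Sigma_n$ be the expected number of vertices $(0,y)$, with $0\le y<n$, that are connected to the top in the half-strip.

\begin{proposition}\label{prop:incr}
There are constants $A_0,n_0$ such that, for every $q\in[1,4)$, some integer $2\le A\le A_0$ satisfies $\Sigma_{An}-\Sigma_n\asymp L(n)$ for all $n\ge n_0$.
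\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:arm}]
Let $q<4$. Apply \eqref{eq:flux}, rotated, to the graph $([-m,m]\times[0,n])\cup([0,m]\times[-1,n])$ with its top side wired. The imaginary part says that the stubs pointing left and those pointing right have the same total connection probability. Letting $m\to\infty$, we see that $\Sigma_{n+1}-\Sigma_n$ is the probability that $(0,-1)$ is connected to the top. Monotonicity and finite energy give
\[
cb_n\le\Sigma_{n+1}-\Sigma_n\le b_{n+1}\le b_n.
\]
Proposition~\ref{prop:incr} now implies $b_n\asymp L(n)/n$. This extends to $q=4$, because $b_n$ is continuous in $q$ by the Perron--Frobenius theorem.

By (P3), $\pi_1^+(R)\ge cb_{3R}\ge cL(R)/R$. Next fix a small $\delta$, and let $E$ be the event that $0$ is connected to height $\delta R$ inside $\La_{2R}$. If $0\lr\partial\La_{2R}$ and $E$ fails, the arm crosses a corridor of length $R$ and height $\delta R$ outside $\La_R$. Applying (P2) in $c/\delta$ disjoint annuli gives, for $R\ge1/\delta$,
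\begin{equation}\label{eq:carl}
\pi_1^+(2R)\le\phi^0_{\mathbb H}[E]+Ce^{-c/\delta}\pi_1^+(R).
\end{equation}
Since $\phi^0_{\mathbb H}[E]\le b_{\delta R}$, iterating \eqref{eq:carl} gives $\pi_1^+(R)\le CL(R)/R$.

With both bounds known, \eqref{eq:carl} for a smaller $\delta$ gives $\phi^0_{\mathbb H}[E]\ge cL(R)/R$. On $E$, the origin is connected to one of $C/\delta$ boxes of radius $\delta R/4$ centred at height $\delta R$. Use this with $R/8$ in place of $R$, and apply (P3) and (P1), to obtain the remaining lower bound.
\end{proof}

\subsection{The Bethe equations}

In this subsection and the next we allow $\ep\in(0,1]$, that is $q\in[0,4)$. We continue a solution from the free-fermion point $\ep=1$, in the manner of Yang and Yang \cite{YY}; see also \cite{DKKMT}.

Let $N=2n+1$ and $f_a(x)=\frac1\pi\arctan(\cot(a\gamma)\tanh\frac{\ep x}2)$. For $0<x_1<\dots<x_n$ put
\[
Z(x)=N(f_{1/4}+f_{3/4})(x)+f_1(2x)-\sum_{k=1}^n\big[f_1(x-x_k)+f_1(x+x_k)\big].
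\]
The \emph{Bethe equations} are $Z(x_j)=j$ for $1\le j\le n$.

Let $\nu$ be the odd function equal to $\#\{k:x_k<x\}$ for $x>0$, and let $s=Z-\nu$. The sum above equals $f_1'*\nu$, and
\[
f_a'(x)=\frac\ep{2\pi}\,\frac{\sin2a\gamma}{\cosh\ep x-\cos2a\gamma},\qquad \widehat{f_a'}(k)=\frac{\sinh(\pi k(1/\ep-a))}{\sinh(\pi k/\ep)}.
\]
Define $K$ by $\hat K=\widehat{f_1'}/(1+\widehat{f_1'})$. It is the convolution of $1/(2\pi\cosh x)$ with $f'_{1/2}$, the latter taken at the parameter $2\ep/(2-\ep)$ in place of $\ep$. So $K$ is non-negative, even and non-increasing on $\mathbb R_+$, with
\[
m:=\int K=\frac{1-\ep}{2-\ep}\le\frac12,\qquad K(0)\le\frac1{2\pi},\qquad K(x)\le\frac C{1+x^2}.
\]
Applying $1-K*$ to $Z+f_1'*Z$, we obtain
\begin{equation}\label{eq:Z}
Z=n+\tfrac12-h+B+K*s,\qquad h(x):=N\big(\tfrac12-\tfrac1\pi\arctan(\sqrt2\sinh x)\big).
\end{equation}
Here we used that $-h'/N$ has Fourier transform $\cosh(\frac{\pi k}4)/\cosh(\frac{\pi k}2)$. The function $B=f_1(2\,\cdot)-K*f_1(2\,\cdot)$ satisfies $B(\infty)=m/2$ and $|B'(x)|\le C/(1+x^2)$. On $\mathbb R_+$, both $h$ and $|h'|$ are decreasing and equal to $\frac{\sqrt2}\pi Ne^{-x}(1+O(e^{-2x}))$.

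\begin{lemma}\label{lem:roots}
For $n\ge n_0$, the Bethe equations have a solution that is analytic in $\ep\in(0,1]$ and has the following properties. One has $x_n=\log n+O(1)$. On $\mathbb R_+$, one has $0\le s\le C$ and $K*s\ge0$. On $[0,x_n]$, one has $Z'=|h'|+O(1)$ and $Z'\ge|h'|/3$.
\end{lemma}

\begin{proof}
Call a solution \emph{admissible} if $Z'>0$ on $[0,x_n]$ and $Z>n$ on $(x_n,\infty]$. We first derive bounds for admissible solutions. Below, $o(1)$ refers to $n\to\infty$ and is uniform in $\ep$.

Let $\bar s=\sup_{\mathbb R_+}s$. We have $s\ge0$ on $\mathbb R_+$ and $s\le1$ on $[0,x_n]$. Since $s$ is odd and $K$ is even and unimodal, $0\le K*s\le m\bar s$ on $\mathbb R_+$. By \eqref{eq:Z},
\begin{equation}\label{eq:tail}
s=\tfrac12-h+B+K*s\ \text{ on }(x_n,\infty),\qquad h(x_n)=\tfrac12+(B+K*s)(x_n).
\end{equation}
So $\bar s\le C$ and $h(x_n)\le C$, which forces $x_n\to\infty$. Inserting $B=m/2+o(1)$ in \eqref{eq:tail} gives
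\[
\bar s\le\tfrac32+o(1),\qquad \tfrac12-o(1)\le h(x_n)\le\tfrac12+2m+o(1).
\]
In particular $x_n=\log n+O(1)$.

For $x\ge0$, we have $|(K*s)'(x)|=|K'*(s-\bar s/2)(x)|\le\bar s\,(K(0)+K(x))$. Since $\frac3{4\pi}<\frac14$, there is a constant $x_*$ such that $|Z'+h'|\le\frac14$ on $[x_*,\infty)$, while $|Z'+h'|\le C$ on $[0,x_*]$. As $|h'|\ge\frac12-o(1)$ on $[0,x_n]$ and $|h'|\ge cn$ on $[0,x_*]$, we get $Z'\ge|h'|/3$ on $[0,x_n]$. Finally,
\begin{align*}
s(x_n+t)&\ge h(x_n)-h(x_n+t)-t/4\ge t/20&&\text{for }0<t\le1,\\
s(x_n+t)&\ge\tfrac12+\tfrac m2-(\tfrac12+2m)/e-o(1)\ge1/20&&\text{for }t\ge1.
\end{align*}

These bounds show that admissible solutions form a compact set when $\ep$ ranges over a compact subset of $(0,1]$. Admissibility is also an open condition. The Jacobian of the equations is
\[
\delta_{jk}Z'(x_j)+f_1'(x_j-x_k)-f_1'(x_j+x_k),
\]
which is positive definite because $\widehat{f_1'}\ge0$. At $\ep=1$ we have $f_1=0$, so the equations decouple and have an admissible solution. The implicit function theorem continues it to all of $(0,1]$.
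\end{proof}

\subsection{An exact formula}

\begin{proposition}\label{prop:exact}
For $n\ge n_0$ and $\ep\in(0,1)$, the solution of Lemma~\ref{lem:roots} satisfies
\begin{equation}\label{eq:exact}
\sin\gamma\,\sin\tfrac\gamma2\ \Sigma_n=\sum_{k=1}^n\big(\cos\tfrac\gamma2-\cos\gamma\,\cosh\ep x_k\big).
\end{equation}
\end{proposition}

A vertical line just left of the half-strip meets $N$ strands of the loop representation, numbered upwards. Let $e_1,\dots,e_{N-1}$ be the Temperley--Lieb generators with loop weight $\sqrt q$. They act on the span $\mathcal W$ of planar pairings of the strands with one through-line. The transfer matrix is
\[
T=\prod_{j\text{ even}}(1+e_j)\prod_{j\text{ odd}}(1+e_j).
\]
For $q>0$ it is primitive on $\mathcal W$; let $\psi$ be its Perron--Frobenius vector.

Let $\mathcal C$ be the linear form that caps the pairs $(1,2),\dots,(2n-1,2n)$ and gives weight $\sqrt q$ to each loop. In the half-strip, a pairing $\alpha$ has probability $\psi_\alpha\mathcal C(\alpha)/\mathcal C(\psi)$. Moreover, $\Sigma_n$ is the expected number of caps lying on the through-line.

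Set $\check R_j(u)=\sin(\gamma-u)+\sin(u)e_j$ and $\xi_j=(-1)^j\gamma/4$. Add an auxiliary strand $0$, and let $\mathrm{tr}_0$ denote its closure. The double-row transfer matrix is
\[
D(u)=\mathrm{tr}_0\big[\check R_0(u-\xi_1)\cdots\check R_{N-1}(u-\xi_N)\,\check R_{N-1}(u+\xi_N)\cdots\check R_0(u+\xi_1)\big].
\]
As in \cite{DdV}, $D(\gamma/4)$ is a positive multiple of $T$.

Let the algebra also act on $(\mathbb C^2)^{\otimes N}$. The generator $e_j$ acts on the spins $j$ and $j+1$, by $0$ on $\uparrow\uparrow$ and $\downarrow\downarrow$, and by $\left(\begin{smallmatrix}e^{i\gamma}&1\\1&e^{-i\gamma}\end{smallmatrix}\right)$ on $\uparrow\downarrow,\downarrow\uparrow$. Let $V_k$ be the sector with $k$ down spins. When $\gamma/\pi$ is irrational, $V_n\cong\mathcal W\oplus V_{n-1}$ as modules \cite{PS}. In this representation, $D(u)$ is Sklyanin's transfer matrix with quantum-group-invariant boundaries \cite{Skl,KS}.

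\begin{theorem}[algebraic Bethe ansatz \cite{Skl}]\label{thm:ABA}
To distinct positive numbers $y_1,\dots,y_k$ is associated a vector $v(y)\in V_k$, continuous in $\gamma$ and $y$, with the following property. Put
\[
Q(u)=\prod_j(\cosh\ep y_j-\cos(2u-\gamma)),\qquad a(u)=[\sin(u-\tfrac\gamma4)\sin(u+\tfrac\gamma4)]^N,
\]
\[
\tau(u)=\frac{\sin(2\gamma-2u)\,a(\gamma-u)\,Q(u+\gamma)-\sin(2u)\,a(u)\,Q(u-\gamma)}{\sin(\gamma-2u)\,Q(u)}.
\]
If $\tau$ has no pole at the zeros of $Q$, then $D(u)v(y)=\tau(u)v(y)$. For $\gamma=\pi/2$, each $v(y_j)$ is non-zero, and $v(y)$ is a non-zero multiple of $v(y_1)\wedge\dots\wedge v(y_k)$.
\end{theorem}

This is \cite[(2.25)--(2.31)]{KKMNST} with the boundary parameters sent to opposite infinities. The last assertion is the free-fermion case of the coordinate form of $v(y)$; see \cite[Proposition~3.4]{KKMNST}. The coordinates are sums of plane waves over signed permutations. At $\gamma=\pi/2$ the two-body factors are proportional to $\coth\frac{y_i-y_j}2\coth\frac{y_i+y_j}2$, which is antisymmetric and even in each variable, so the sum is a determinant.

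Evaluating the numerator of $\tau$ at $u=(\gamma+i\ep y_j)/2$ shows that the condition on poles reads $Z(y_j)\in\Z$, with $Z$ built from the $y_j$. In particular, it holds for $x=(x_1,\dots,x_n)$.

\begin{proof}[Proof of Proposition~\ref{prop:exact}]
Both sides of \eqref{eq:exact} are analytic in $\gamma\in(0,\pi/2)$. So we may assume that $\gamma$ is close to $\pi/2$ and that $\gamma/\pi$ is irrational.

\emph{Identification of $\psi$.} At $\gamma=\pi/2$, each $1+e_j$ acts on $V_k$ as the $k$-th exterior power of its action on $V_1$, and has determinant $1$ on $V_1$. Each $x_j$ solves the one-particle equation. Thus $v(x_j)$ is an eigenvector of $T$, with eigenvalue
\[
\mu_j=\frac{\sqrt2\cosh x_j+1}{\sqrt2\cosh x_j-1}>1,
\]
and these eigenvalues are distinct. On $V_1$, complex conjugation composed with $\mathrm{diag}((-1)^j)$ turns $1+e_j$ into $1-e_j=(1+e_j)^{-1}$. So the spectrum of $T$ on $V_1$ is $\{1,\mu_1^{\pm1},\dots,\mu_n^{\pm1}\}$.

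It follows that $v(x)\ne0$, that its eigenvalue $\prod\mu_j$ is simple and strictly dominant on $V_n$, and that it exceeds the spectral radius on $V_{n-1}$. These properties persist for $\gamma$ near $\pi/2$. Hence $v(x)$ corresponds to $\psi$, and $D(u)\psi=\tau(u)\psi$.

\emph{Expansion at infinity.} Let $t=e^{i\gamma}$ and $g_j=t-e_j$. The $g_j$ satisfy the braid relations, $g_j^{-1}=t^{-1}-e_j$, and $2ie^{iu}\check R_j(u)=g_j-e^{2iu}g_j^{-1}$. We compare the coefficients of $-t^{N-1}e^{2iu}$ in $(2ie^{iu})^{2N}D(u)$ and $(2ie^{iu})^{2N}\tau(u)$, expanded in powers of $e^{2iu}$. For $\tau$, this coefficient is
\begin{equation}\label{eq:tau1}
4N\cos\tfrac\gamma2\cos\gamma-8\sin\gamma\sin3\gamma\sum_k\cosh\ep x_k .
\end{equation}
For $D$, it is $D_1=t^{1-N}\sum_j(e^{-2i\xi_j}D_j^-+e^{2i\xi_j}D_j^+)$. Here $D_j^-$ and $D_j^+$ are obtained from $\mathrm{tr}_0[g_0\cdots g_{N-1}g_{N-1}\cdots g_0]$ by inverting the first and the second factor $g_{j-1}$, respectively. As tangles, they are loops encircling all strands except strand $j$.

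We compute $\mathcal C(D_1\alpha)/\mathcal C(\alpha)$ for a pairing $\alpha$. Each cap not containing $j$ can be pulled through the loop by Reidemeister moves, producing a factor $t^2$. The term $j=N$ therefore contributes $4\cos\frac\gamma2\cos\gamma$, and the contribution of any cap reduces to the case $N=3$. In that case, expanding the crossings and using the braid relations gives
\[
D_1^\pm=t^2O,\qquad D_2^\pm=t^2g_1^{\pm1}Og_1^{\mp1},\qquad O=2\cos3\gamma+4\sin^2\!\gamma\ e_2 .
\]
A cap lying on a closed loop thus contributes $w=8\cos\frac\gamma2\cos^22\gamma/\cos\gamma$. A cap lying on the through-line contributes
\[
4\cos\tfrac\gamma2\,(\cos\gamma+\cos3\gamma)-8\sin^2\!\gamma\cos\tfrac{5\gamma}2=w+w',\qquad w':=\frac{8\sin^2\!\gamma\,\sin3\gamma\,\sin\frac\gamma2}{\cos\gamma}.
\]
Averaging over $\alpha$, we find that \eqref{eq:tau1} equals $4\cos\frac\gamma2\cos\gamma+nw+w'\Sigma_n$. Since $\cos^2\gamma-\cos^22\gamma=\sin\gamma\sin3\gamma$, this is \eqref{eq:exact}.
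\end{proof}

\subsection{Proof of Proposition~\ref{prop:incr}}

Now $0<\ep\le2/3$, so $m\ge1/4$. Let $\sh(x)=\sinh(\ep x)/\ep$ and $X=x_n$, so that $\sh(X)\asymp L(n)$. The Fourier transform of $h'$ gives $\int_0^\infty\cosh(\ep x)|h'|\,dx=\frac N2\cos\frac\gamma2/\cos\gamma$. Integrating by parts in \eqref{eq:exact}, we get
\begin{equation}\label{eq:int}
\frac{\sin\gamma\sin\frac\gamma2}{\ep^2\cos\gamma}\,\Sigma_n=\int_0^\infty\sh(x)\,\Delta(x)\,dx+O(1),
\end{equation}
where $\Delta:=h-n+\nu=\frac12-s+B+K*s$. The prefactor is of order $1$. The function $\Delta$ is bounded and equals $h$ beyond $X$, so the range $x>X$ contributes $O(\sh X)$.

\paragraph{Small $\ep$.} Write
\[
s=\tfrac12\sgn+(1-\ep)\,\sgn\cdot\mathbf 1_{|x|>X}+s_0+s_1,
\]
with $s_0$ supported in $[-X,X]$ and $s_1$ supported outside it. We show that $s_0$ and $s_1$ each contribute $O(\sh X)$ to the integral over $[0,X]$.

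On $[x_j,x_{j+1}]$, with $x_0=0$, we have $\int s_0Z'=0$. So $|\int s_0|$ is at most the oscillation of $1/Z'$ on this interval. There $|h'|\ge c(n-j)$, and Lemma~\ref{lem:roots} gives $1/Z'=1/|h'|+O((n-j)^{-2})$. Since $1/|h'|$ is increasing and bounded on $[0,X]$, these oscillations have bounded sum. The intervals have bounded length, so $s_0$ and $K*s_0$ have bounded primitives. An integration by parts gives the claim for $s_0$.

Let $\chi(x)=(1+||x|-X|)^{-1/2}$. From \eqref{eq:tail} and $m(2-\ep)=1-\ep$, we get $|s_1|\le C\chi+K*|s_1|$. We also have $\chi(x-y)\le\chi(x)(1+|y|^{1/2})$ and $\int K^{*k}(y)(1+|y|^{1/2})\,dy\le2^{-k}(1+Ck)$. Iterating gives $|s_1|\le C\chi$. Hence $\int_0^X|K*s_1|\le C$, which gives the claim for $s_1$.

The part $x<-X$ of the indicator contributes $O(1/X)$ to $K*s$ on $[0,X]$. The right-hand side of \eqref{eq:int} is therefore $\Phi(X)+O(\sh X)$, where
\[
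\Phi(X)=\int_0^X\sh(x)\big(B+\tfrac12K*\sgn\big)(x)\,dx+(1-\ep)\int_0^X\sh(X-y)\Big(\int_y^\infty K\Big)dy .
\]
The function $\Phi$ does not depend on $n$. Since $B+\frac12K*\sgn\to m$ at infinity, and the derivative of the second term lies in $[0,\sh X]$, we have $\Phi'(X)\asymp\sh(X)$ for large $X$.

Now $x_{An}-x_n=\log A+O(1)$. If $\ep\le1/\log A$ and $n\ge A$, then $\sh(x_{An})\le C\,\sh(x_n)$, with $C$ independent of $A$. For a large constant $A$, the increment of $\Phi$ dominates the errors. This proves the proposition for $\ep\le\ep_0:=1/\log A$.

\paragraph{The range $\ep_0\le\ep\le2/3$.} It suffices to show that $\Sigma_n\asymp n^\ep$, and then to take another large constant $A$. The upper bound is clear from \eqref{eq:int}.

Enlarge $x_*$ so that $B\ge0$ on $[x_*,\infty)$. For $x_j\ge x_*$, equation \eqref{eq:Z} and $K*s\ge0$ give $h(x_j)\ge n-j+\frac12$. Hence $\Delta\ge h-\lfloor h+\frac12\rfloor$ on $[x_*,\infty)$. The substitution $v=h(x)$ yields
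\[
\int_0^\infty\sh(x)\Delta(x)\,dx\ge\frac1{2\ep}\Big(\frac{\sqrt2N}\pi\Big)^{\ep}\int_0^\infty\frac{v-\lfloor v+\frac12\rfloor}{v^{1+\ep}}\,dv-C .
\]
The last integral equals $\frac{1+\ep}2\int_0^\infty\mathrm{dist}(v,\Z)^2v^{-2-\ep}\,dv\ge c$. Thus $\Sigma_n\ge cn^\ep$ for large $n$.\qed

\end{document}
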